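\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\tphi}{\widetilde\phi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Uniqueness in convex domains]{Morse index and uniqueness of positive solutions of the singularly perturbed Dirichlet problem in convex domains}
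\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the problem
\[
-\eps^2\Delta v+v=v^p\ \mbox{ in }\Omega,\qquad v>0\ \mbox{ in }\Omega,\qquad v=0\ \mbox{ on }\partial\Omega,
\]
where $\Omega\subset\R^N$, $N\ge2$, is any smooth bounded convex domain and $p>1$ is subcritical. We prove that for small $\eps$ it has exactly one solution, and that this solution is nondegenerate and has Morse index one. Nothing is assumed on the energy or the Morse index of the solutions, nor on the symmetry or the strict convexity of $\Omega$. The main step shows that the exact reduced energy of a spike is a strictly convex function of its position.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^N$, $N\geq2$, be a smooth bounded domain, and let $p>1$, with $p<\frac{N+2}{N-2}$ if $N\ge3$. This paper is about the number of solutions of
\begin{equation}\label{problem}
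\left\{\begin{array}{ll}
-\eps^2\Delta v+v=v^p&\mbox{in }\Omega\\
v>0&\mbox{in }\Omega\\
v=0&\mbox{on }\partial\Omega
\end{array}\right.
\end{equation}
when $\Omega$ is convex and $\eps>0$ is small. Up to a constant factor in the unknown, the equation is $-\Delta v+\lambda v=v^p$ with $\lambda=\eps^{-2}$.

A \emph{least energy solution} exists for every $\eps$. As $\eps\to0$ it develops one spike, located where the distance from $\partial\Omega$ is largest (Ni and Wei \cite{NW}). Other critical points of the distance function, or the topology of the domain, produce further solutions with one or several spikes, see e.g. \cite{CDNY,DFW,Wei96,Wei00}. Thus uniqueness fails in many nonconvex domains.

In convex domains uniqueness is expected. The question goes back to \cite{GNN,Dancer88}; see \cite{MPPR} for the version with a linear term. In a ball the answer is given by \cite{GNN} and Kwong's theorem \cite{Kwong}. For small $\eps$, Dancer \cite{Dancer00} proved uniqueness in domains which are symmetric and convex in $N$ orthogonal directions. Without symmetry, the results known to us concern solutions with a prescribed number of spikes, under strict convexity or nondegeneracy conditions on $\Omega$, as in \cite{Wei96,Wei00}, or solutions with bounded Morse index \cite{Dancer05}. Gallo, Mosconi and Squassina \cite{GMS} obtained a power concave solution in every convex domain, but not its uniqueness.

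More is known for the Lane--Emden equation $-\Delta v=v^p$ in convex \emph{planar} domains. Lin \cite{Lin} proved that the least energy solution is unique. De Marchis, Grossi, Ianni and Pacella \cite{DGIP} proved uniqueness of all positive solutions for large $p$, and this has now been extended to all $p>1$ in \cite{BCDT,CLPZZ}. These results do not cover \eqref{problem}: they are two-dimensional, and they use the homogeneity of the nonlinearity.

We follow the strategy of \cite{DGIP}. There every solution is shown to have a single spike, and the small eigenvalues of the linearized operator are identified with those of the Hessian of the Robin function, which is positive definite in a convex domain by \cite{CF}. Two obstacles appear when this is applied to \eqref{problem}.

The first is that no asymptotic expansion determines the small eigenvalues. If $\Omega$ contains a long cylindrical part, the eigenvalue corresponding to a translation along the axis is exponentially smaller than the error terms. The second is that no bound on the number of spikes is available, and the limit equation has bounded positive solutions which do not decay \cite{Dancer01}.

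To deal with the first obstacle we work with the exact reduced energy. For a smooth bounded convex domain $\cO$ and a point $y\in\cO$ far from $\partial\cO$, the Lyapunov--Schmidt method gives a spike $u_y$ centered at $y$, which solves $-\Delta u+u=u^p$ in $\cO$ up to $N$ Lagrange multipliers (Lemma \ref{lem:LS}). Its energy is
\begin{equation}\label{defJ}
\cJ(y):=\int_\cO\Big(\frac{|\nabla u_y|^2+u_y^2}{2}-\frac{u_y^{p+1}}{p+1}\Big).
\end{equation}
This function plays here the role of the Robin function.

\begin{theorem}\label{thm:convex}
There is $R_1=R_1(N,p)$ such that, for every smooth bounded convex domain $\cO\subset\R^N$, the matrix $D^2\cJ(y)$ is positive definite whenever $y\in\cO$ and $\dist(y,\partial\cO)>R_1$.
\end{theorem}

The second obstacle is removed by the next theorem. We denote by $U$ the positive radial solution of $-\Delta U+U=U^p$ in $H^1(\R^N)$, and we extend by zero the functions which vanish on the boundary of a domain.

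\begin{theorem}\label{thm:spike}
Let $\Omega$ be smooth, bounded and convex, and let $v_n$ solve \eqref{problem} with $\eps=\eps_n\to0$. Then, up to a subsequence, there are points $\xi_n\to\xi\in\Omega$ such that $v_n(\xi_n+\eps_n\,\cdot)\to U$ in $H^1(\R^N)$.
\end{theorem}

Together they give our main result.

\begin{theorem}\label{thm:main}
Let $N\ge2$, let $p>1$ be subcritical and let $\Omega\subset\R^N$ be a smooth bounded convex domain. There is $\eps^\star=\eps^\star(\Omega,p)>0$ such that \eqref{problem} has exactly one solution for every $\eps<\eps^\star$. This solution is nondegenerate and has Morse index one. A negative power of it has positive definite Hessian, so it has convex superlevel sets and only one critical point.
\end{theorem}

The boundary may contain flat or ruled pieces, and the largest ball in $\Omega$ need not be unique. Uniqueness for \emph{every} $\eps>0$ is not obtained here.

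To prove Theorem \ref{thm:convex} we first show that a negative power of $u_y$ is strictly convex. For this we use the convex envelope method of \cite{ALL}, with the test function of \cite{Kennington}, and a computation from the constant rank theory \cite{CF,KL}. We then take the second variation along a path on which the Legendre transform of this power is affine, as in the proofs of Brascamp--Lieb inequalities \cite{BL}. This gives an exact formula for $D^2\cJ$ whose positive terms dominate the others.

To prove Theorem \ref{thm:spike} we use moving planes with an error term, in the spirit of \cite{ABR}, to isolate the two outermost spikes. The attraction exerted on them is then incompatible with the convexity of $\cJ$. This last step is the analogue of the theorem of Grossi and Takahashi \cite{GT} used in \cite{DGIP}.

Section \ref{sec:prelim} contains the preliminary material. Theorems \ref{thm:convex}, \ref{thm:spike} and \ref{thm:main} are proved in Sections \ref{sec:convex}, \ref{sec:spike} and \ref{sec:main} respectively.

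\tableofcontents

\section{Preliminary results}\label{sec:prelim}

\subsection{The limit equation}
We use the following facts about
\begin{equation}\label{eq}
-\Delta u+u=u^p .
\end{equation}

\begin{lemma}[\cite{GNN2,Kwong,NT}]\label{lem:U}
Every positive solution of \eqref{eq} in $\R^N$ which tends to zero at infinity is a translate of $U$. One has $U'(r)<0$ for $r>0$, $U''(0)<0$, and $U'/U\to-1$, $U''/U\to1$ as $r\to\infty$. The kernel of $-\Delta+1-pU^{p-1}$ in $H^1(\R^N)$ is spanned by $\partial_1U,\dots,\partial_NU$.
\end{lemma}

We fix $\kappa:=\frac12\min\{1,p-1\}$, then $\theta>0$ so small that
\begin{equation}\label{theta}
p(2\theta)^{p-1}\le\tfrac12,\qquad \theta^\kappa\le\tfrac12,\qquad (p-1)\theta^{p-1-\kappa}\le\kappa,
\end{equation}
and then $r_0\ge2$ with $U(r_0)<\theta$. By Lemma \ref{lem:U} the function $UU''/U'^2$ is bounded from above. So we can fix $\beta\ge2\max\{1,p-1\}$ such that $U^{-\beta/2}$, and hence also $U^{-\beta}$, has positive definite Hessian in $\R^N$.

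\begin{lemma}\label{lem:decay}
Let $0\le u\le M_0$ be continuous in $\R^N$ and vanish outside an open set $\cO$. Let $\cC$ be a closed set such that $u\le2\theta$ and \eqref{eq} holds in $\cO\setminus\cC$. Then for every $\eta\in(0,1)$
\[
u(x)\le C(\eta,M_0)\,e^{-(1-\eta)\dist(x,\cC)} .
\]
\end{lemma}
\begin{proof}
Suppose that $\Delta u\ge k^2u$ in $\cO\cap B_r(x)$. Comparison with the radial solution gives $u(x)\le M_0/I(kr)$, where $I(s)$ is the mean of $e^{s\omega_1}$ over the unit sphere. With $k^2=\frac12$ this shows that $u$ is as small as we like at a large fixed distance from $\cC$. The same bound can then be used with $k$ close to $1$.
\end{proof}

\begin{lemma}\label{lem:monotone}
Let $u>0$ solve \eqref{eq} in $B_{2r}$, with $\partial_eu<0$ for some direction $e$. Then
\[
\int_{B_r}u^{p+1}\le Cr^{N-2\frac{p+1}{p-1}},
\]
and the exponent is negative.
\end{lemma}
\begin{proof}
The linearized equation has the positive solution $-\partial_eu$, so its quadratic form is nonnegative. Test the form with $u\zeta^k$, where $\zeta$ is a standard cut-off function and $k=\frac{p+1}{p-1}$. This gives $(p-1)\int u^{p+1}\zeta^{2k}\le k^2\int u^2\zeta^{2k-2}|\nabla\zeta|^2$, and H\"older's inequality concludes.
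\end{proof}

\subsection{The reduced energy}
Let $Z$ be the gradient of a nonzero, radially nonincreasing function in $C_c^\infty(B_1)$, and put $Z_y=Z(\cdot-y)$. Then $\int Z=0$, $\int UZ=0$, and $\int Z\otimes\nabla U$ is a positive multiple of the identity. Hence Lemma \ref{lem:U} implies
\begin{equation}\label{bordered}
\Phi\in H^1(\R^N),\ \ (-\Delta+1-pU^{p-1})\Phi=\bc\cdot Z,\ \ \int\Phi Z=0\quad\Longrightarrow\quad\Phi=0,\ \bc=0 .
\end{equation}
Let $\cO$ be a smooth bounded convex domain. For $u\in H^1_0(\cO)$ and $\bc\in\R^N$ we set
\[
F_y(u,\bc):=\Big(-\Delta u+u-u_+^p-\bc\cdot Z_y,\ \int uZ_y\Big)\in H^{-1}(\cO)\times\R^N .
\]
The following is the usual reduction, see \cite{FW}.

\begin{lemma}\label{lem:LS}
There are $R_0,\delta_0,C>0$, depending only on $N$ and $p$, with the following properties. If $y\in\cO$ and $\dist(y,\partial\cO)>R_0$, then $F_y$ has exactly one zero $(u_y,\bc_y)$ in the set
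\[
\|u-U(\cdot-y)\|_{H^1(\R^N)}+|\bc|\le\delta_0 .
\]
In this set $\|DF_y^{-1}\|\le C$ and
\begin{equation}\label{stab}
\|u-u_y\|_{H^1}+|\bc-\bc_y|\le C\|F_y(u,\bc)\| .
\end{equation}
The zero is a $C^1$ function of $y$, and $\|u_y-U(\cdot-y)\|_{H^1}+|\bc_y|\to0$ as $\dist(y,\partial\cO)\to\infty$, uniformly in $\cO$.
\end{lemma}
\begin{proof}
Take $y=0$, and let $\bar U$ be $U$ cut off at radius comparable with $\dist(0,\partial\cO)$. Then $F_0(\bar U,0)\to0$ as this distance diverges.

The operator $DF_0(\bar U,0)$ is Fredholm of index zero. Its inverse is uniformly bounded when the distance is large. Otherwise a normalized sequence of approximate null vectors would converge weakly to a solution of the system in \eqref{bordered}, and this solution would be nonzero because multiplication by $U^{p-1}$ is compact from $H^1$ to $H^{-1}$.

Finally, $DF_0$ is uniformly continuous on bounded sets, with a modulus independent of $\cO$. The inverse and implicit function theorems give all the assertions.
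\end{proof}

\noindent{\bf Notation.} When $y$ and a vector $e$ are fixed, we translate so that $y=0$ and write
\begin{gather*}
u:=u_0,\qquad\bc:=\bc_0,\qquad\cR:=\bc\cdot Z,\qquad\cL:=-\Delta+1-pu^{p-1},\\
\phi:=\frac{d}{ds}\Big|_{s=0}u_{se},\qquad\bc':=\frac{d}{ds}\Big|_{s=0}\bc_{se},\qquad\tphi:=\phi+\partial_eu .
\end{gather*}
Differentiating $F_y(u_y,\bc_y)=0$ we find
\begin{equation}\label{eqphi}
\cL\phi=\bc'\cdot Z-\partial_e\cR,\qquad\cL\tphi=\bc'\cdot Z,\qquad\int\tphi Z=0 .
\end{equation}
Therefore
\begin{equation}\label{J1}
\partial_e\cJ(0)=\int\cR\phi=-\int\cR\,\partial_eu .
\end{equation}
At the point $se$ this reads $\partial_e\cJ(se)=\bc_{se}\cdot\int\partial_eZ(x)\,u_{se}(x+se)\,dx$. So $\cJ\in C^2$ and
\begin{equation}\label{J2}
\partial_e^2\cJ(0)=-\int(\bc'\cdot Z)\,\partial_eu-\int\cR\,\partial_e\tphi .
\end{equation}

\begin{lemma}\label{lem:seq}
Consider a sequence of domains $\cO$ with $\dist(0,\partial\cO)\to\infty$, and unit vectors $e\to e_\infty$. Then $u\to U$ and $\phi\to-\partial_{e_\infty}U$ in $C^\infty_{loc}$. Moreover, eventually $u>0$ in $\cO$, $u<\theta$ outside $B_{r_0}$, and
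\begin{equation}\label{bounds}
u\le C_\eta e^{-(1-\eta)|x|},\qquad|\phi|\le Cu ,
\end{equation}
with constants independent of the domain.
\end{lemma}
\begin{proof}
The function $u_+$ is a subsolution in $\R^N$ of a subcritical equation, and $u\to U$ in $H^1$. Local estimates give $u\to U$ in $C^\infty_{loc}$ and $u_+\to U$ uniformly. The maximum principle in $\cO\setminus B_1$ gives $u>0$, and Lemma \ref{lem:decay} gives the decay.

By Lemma \ref{lem:LS}, $(\phi,\bc')$ is bounded in $H^1\times\R^N$. By \eqref{eqphi} and \eqref{bordered} its limit is $(-\partial_{e_\infty}U,0)$. In $\cO\setminus B_{r_0}$ the operator $\cL$ satisfies the maximum principle, $\cL\phi=0$, and \eqref{theta} yields
\[
\cL(u-u^{1+\kappa})\ge\kappa u^{1+\kappa}-(p-1)u^p\ge0,\qquad u-u^{1+\kappa}\ge u/2 .
\]
The bound on $\phi$ follows by comparison.
\end{proof}

\section{Proof of Theorem \ref{thm:convex}}\label{sec:convex}

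In this section we work along a sequence as in Lemma \ref{lem:seq}. We omit its index, and all statements hold for large values of it.

Put $\gamma=1/\beta$, $a=1+\gamma$ and $w:=u^{-\beta}$. For any positive function $u$,
\begin{equation}\label{change}
-\Delta u+u-u^p=\gamma w^{-\gamma-1}\big(\Delta w-T(w,\nabla w)\big),
\end{equation}
where
\[
T(w,\xi):=\frac{a|\xi|^2}{w}-b(w),\qquad b(w):=\beta(w-w^{1-m}),\qquad m:=\frac{p-1}{\beta}\in(0,1].
\]
Thus $\Delta w=T(w,\nabla w)$ outside $B_1$. Since $w^{-m}=u^{p-1}$,
\begin{equation}\label{b2}
(w^2b)''=\beta w\big[6-(3-m)(2-m)u^{p-1}\big]\ge3\beta w\qquad\mbox{where }u\le\theta .
\end{equation}
The linearized operator and the second differential of $T$ are
\begin{gather*}
\cA\psi:=\Delta\psi-\frac{2a}{w}\nabla w\cdot\nabla\psi+q\psi,\qquad q:=\frac{a|\nabla w|^2}{w^2}+b'(w),\\
T''[(t,\zeta),(t,\zeta)]=\frac{2a}{w}\Big|\zeta-\frac tw\nabla w\Big|^2-b''(w)t^2,\qquad(t,\zeta)\in\R\times\R^N .
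\end{gather*}
We write $\mathsf j\psi=(\psi,\nabla\psi)$, and subscripts denote derivatives. Outside $B_1$, differentiation of the equation gives
\begin{equation}\label{diff}
\cA w_i=0,\qquad\cA w_{ij}=T''[\mathsf jw_i,\mathsf jw_j],\qquad\cA\psi_i=(\cA\psi)_i+T''[\mathsf jw_i,\mathsf j\psi].
\end{equation}

\subsection{Convexity of a power of the spike}

\begin{proposition}\label{prop:power}
There is $\delta=\delta(N,p)>0$ such that $H:=D^2w$ satisfies
\begin{equation}\label{Hbounds}
H\ge\frac{\nabla w\otimes\nabla w}{2w}\qquad\mbox{and}\qquad H\ge\delta\,u^\kappa w\,I\qquad\mbox{in }\cO .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. The function $u^{-\beta/2}$ is convex.}

This is the first inequality in \eqref{Hbounds}. In this step only, we replace $\beta$ by $\beta/2$ in the definitions of $w,\gamma,a,m,b$ and $T$. Formulas \eqref{change} and \eqref{b2} remain valid.

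Let $w_*$ be the convex envelope of $w$ in $\cO$, and let $u_*=w_*^{-\gamma}\ge u$. The function $w$ is bounded below by a positive multiple of a negative power of $\dist(\cdot,\partial\cO)$, which is convex. Hence $u_*\to0$ at $\partial\cO$.

By \eqref{bounds}, $w$ grows exponentially, uniformly along the sequence. It also converges in $C^2_{loc}$ to a function with positive definite Hessian. So the tangent plane to $w$ at any point of $\overline{B_{r_0}}$ lies strictly below $w$ at all other points of $\cO$. In particular $w_*=w$ in $\overline{B_{r_0}}$. Since $w_*$ is convex and $w(0)<\min_{\partial B_{r_0}}w$, it follows that $u_*<\theta$ outside this ball.

Suppose that $u_*-u$ has a positive maximum at $x$. Then $x\notin\overline{B_{r_0}}$. There are $x_i\in\cO$ and $t_i>0$ with
\[
\sum t_i=1,\qquad x=\sum t_ix_i,\qquad w_*(x)=\sum t_iw(x_i).
\]
A supporting plane of $w_*$ at $x$ is tangent to $w$ at every $x_i$. So the gradients $\nabla w(x_i)$ have a common value $\xi$, and no $x_i$ lies in $\overline{B_{r_0}}$. For $y$ near $x$ let
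\[
\bar w(y):=\sum t_i\,w\Big(x_i+\frac{w(x_i)}{w_*(x)}(y-x)\Big).
\]
Then $\bar w\ge w_*$, with equality at $x$, and $\nabla\bar w(x)=\xi$. By \eqref{b2} and Jensen's inequality, at $x$ we have
\[
\Delta\bar w=\frac{a|\xi|^2}{\bar w}-\frac1{\bar w^2}\sum t_i\,w(x_i)^2\,b(w(x_i))\le T(\bar w,\xi).
\]
By \eqref{change}, $\bar u=\bar w^{-\gamma}$ satisfies $\Delta\bar u\ge\bar u-\bar u^p$ at $x$. Since $u(x)<\bar u(x)<\theta$, we get $\Delta(\bar u-u)(x)>0$. But $\bar u-u$ has a local maximum at $x$. This contradiction gives $u_*=u$.

\medskip
\emph{Step 2. The lower bound on $H$.}

We return to $w=u^{-\beta}$. Let $s=1-\kappa/\beta$, so that $u^\kappa w=w^s$, and let $\lambda\ge0$ be the least eigenvalue of $H$. By the local convergence we can choose $\delta\in(0,\kappa/8]$ with $\lambda\ge\delta w^s$ in $\overline{B_{r_0}}$.

Suppose that this inequality fails somewhere in $\cO$. Since $\lambda\ge0$ and $w^{s-a}\to0$ at $\partial\cO$, the function $(\delta w^s-\lambda)/w^a$ has a positive maximum $\tau$ at some $x\in\cO\setminus\overline{B_{r_0}}$. Put
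\[
z:=\delta w^s-\tau w^a,\qquad A:=H-zI .
\]
Then $A\ge0$ in $\cO$, and after a rotation $A(x)e_1=0$. At $x$ we have $w\ge1$, $0\le z\le\delta w^s$ and $-w\,z'(w)\le a\delta w^s$.

A direct computation gives, outside $B_1$ and for every real $t$,
\[
\cA w^t=w^t\Big[(t-1)(t-a)\frac{|\nabla w|^2}{w^2}+\beta(1-t)(1-u^{p-1})+(p-1)u^{p-1}\Big].
\]
Hence $\cA w^s\ge\kappa w^s$ and $\cA w^a=(pu^{p-1}-1)w^a\le0$ at $x$. Thus $\cA z\ge\kappa\delta w^s$ there.

Let $\mu=w_1(x)/w(x)$ and $Y(y)=e_1+\mu(y-x)$. The function $A(Y,Y)$ is nonnegative and vanishes at $x$. So at $x$ we have $\nabla A_{11}=0$ and
\[
0\le\cA w_{11}-\cA z+4\mu\sum_k\partial_kA_{1k}+2\mu^2\tr A .
\]
By \eqref{diff} and the equation, at $x$,
\begin{align*}
\cA w_{11}&=\frac{2az^2}{w}+\mu^2\Big(\frac{2a|\nabla w|^2}{w}-4az-w^2b''\Big),\\
\sum_k\partial_kA_{1k}&=\mu\,(2az-qw-wz'),\qquad\tr A\le\frac{a|\nabla w|^2}{w}-b .
\end{align*}
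The terms containing $|\nabla w|^2$ cancel. Using \eqref{b2} and $a\le2$ we obtain
\begin{align*}
0&\le\frac{2az^2}{w}-\cA z+\mu^2\big(4az-4wz'-(w^2b)''\big)\\
&\le(2a\delta-\kappa)\,\delta w^s+\mu^2(8a\delta-3\beta)\,w<0,
\end{align*}
which is absurd.
\end{proof}

\subsection{Two pointwise identities}
To a smooth function $\varphi$ in $\cO$ we associate
\begin{equation}\label{objects}
\begin{gathered}
h:=\frac{\beta\varphi}{u},\qquad\psi:=wh,\qquad X:=H^{-1}\nabla\psi,\qquad\chi:=X\cdot\nabla\psi,\qquad g:=\frac\chi w,\\
\sigma:=\frac{X\cdot\nabla w}{w}-h,\qquad M:=DX,\qquad\Xi:=\gamma u\big[(\gamma+1)h^2-g\big],
\end{gathered}
\end{equation}
where $M_{ik}=\partial_kX_i$. Their meaning is the following. If the Legendre transform of $w$ moves along a straight line and $u$ has first variation $\varphi$, then $u$ has second variation $\Xi$. We only need the algebraic consequences of the definitions. Note that
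\begin{equation}\label{phiX}
\varphi=-X\cdot\nabla u-\gamma u\sigma,
\end{equation}
and that $HM=D^2\psi-\sum_iX_iD^2w_i$ is symmetric.

\begin{lemma}\label{lem:identities}
{\rm(i)} In any open subset of $\cO\setminus\overline{B_1}$ where $\cL\varphi=0$,
\[
\cL\Xi-p(p-1)u^{p-2}\varphi^2=\frac{\gamma u}{w}\Big[2\tr\big((M-\sigma I)^TH(M-\sigma I)\big)+(w^2b)''\sigma^2\Big].
\]
{\rm(ii)} Let $\ell=\gamma(p+1)$ and $Y=(\tr M-\ell\sigma+\ell h)X-MX$. Then in $\cO$
\[
(p+1)\big(u^p\Xi+pu^{p-1}\varphi^2\big)=u^{p+1}\big[(\tr M-\ell\sigma)^2+\ell\sigma^2-\tr M^2\big]-\dv(u^{p+1}Y).
\]
\end{lemma}

\begin{proof}
(i) We have
\[
\Big(w-t\psi+\frac{t^2}2\chi\Big)^{-\gamma}=u+t\varphi+\frac{t^2}{2}\Xi+O(t^3).
\]
Insert this into \eqref{change}. The terms of order $t$ give $\cA\psi=0$, and those of order $t^2$ give
\begin{equation}\label{i1}
\cL\Xi-p(p-1)u^{p-2}\varphi^2=\frac{\gamma u}{w}\big(\cA\chi-T''[\mathsf j\psi,\mathsf j\psi]\big).
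\end{equation}
We sum over repeated indices. From $\chi=2X_i\psi_i-X_iX_jw_{ij}$ and $HX=\nabla\psi$ we get
\[
\chi_k=2X_i\psi_{ik}-X_iX_jw_{ijk},\qquad\Delta\chi=2X_i\Delta\psi_i-X_iX_j\Delta w_{ij}+2\tr(M^THM).
\]
Hence $\cA\chi=2X_i\cA\psi_i-X_iX_j\cA w_{ij}+2\tr(M^THM)$. Since $X_i\,\mathsf jw_i=\mathsf j\psi+(\sigma w,0)$, formulas \eqref{diff} give
\begin{equation}\label{i2}
\cA\chi-T''[\mathsf j\psi,\mathsf j\psi]=2\tr(M^THM)-\Big(\frac{2a|\nabla w|^2}{w}-w^2b''\Big)\sigma^2 .
\end{equation}
Moreover $0=\cA\psi-X_i\cA w_i=\tr(HM)-qw\sigma$. Together with $\tr H=T(w,\nabla w)$ this gives
\[
\tr(M^THM)=\tr\big((M-\sigma I)^TH(M-\sigma I)\big)+\Big(\frac{a|\nabla w|^2}{w}+2wb'+b\Big)\sigma^2 .
\]
Substituting into \eqref{i2} and \eqref{i1} proves (i).

(ii) Put $\rho=u^{p+1}=w^{-\ell}$, $k=h+\sigma=X\cdot\nabla w/w$ and $j=MX\cdot\nabla w/w$. Then $X\cdot\nabla h=g-hk$ and $X\cdot\nabla\sigma=j-k\sigma$. Therefore
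\begin{align*}
\rho^{-1}\dv\big(\rho[(\tr M)X-MX]\big)&=(\tr M)^2-\tr M^2-\ell k\tr M+\ell j,\\
\rho^{-1}\dv\big(\rho(h-\sigma)X\big)&=g-j+(h-\sigma)\big(\tr M-(\ell+1)k\big).
\end{align*}
Adding $\ell$ times the second line to the first,
\[
\rho^{-1}\dv(\rho Y)=(\tr M-\ell\sigma)^2+\ell\sigma^2-\tr M^2+\ell\big[g-(\ell+1)h^2\big].
\]
It remains to note that $u^p\Xi+pu^{p-1}\varphi^2=-\gamma\rho\,[g-(\ell+1)h^2]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:convex}}

\begin{proof}
If the theorem is false, there is a sequence as in Lemma \ref{lem:seq} with $\partial_e^2\cJ(0)\le0$.

We use \eqref{objects} with $\varphi=\phi$, and we mark with a tilde the objects associated with $\tphi$. The function $-\partial_eu$ has $\psi=\partial_ew$, $X=e$ and $\sigma=0$. Since $\phi=\tphi-\partial_eu$, we get
\begin{equation}\label{cov}
X=\widetilde X+e,\qquad M=\widetilde M,\qquad\sigma=\widetilde\sigma,\qquad\Xi=\widetilde\Xi-2\partial_e\tphi+\partial_e^2u .
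\end{equation}
Set
\[
\cB:=\cL\widetilde\Xi-p(p-1)u^{p-2}\tphi^{\,2},\qquad\mathcal I:=\int_\cO u^{p+1}\big(|M|^2+\sigma^2\big).
\]
By Lemma \ref{lem:identities}(i), \eqref{b2} and \eqref{Hbounds}, there is $c>0$ such that
\begin{equation}\label{Bpos}
u\,\cB\ge c\,\big(u^{2+\kappa}|M|^2+u^2\sigma^2\big)\qquad\mbox{in }\cO\setminus B_{r_0}.
\end{equation}

\medskip
\emph{Step 1. We prove that $\mathcal I<\infty$ and}
\begin{equation}\label{formula}
2\,\partial_e^2\cJ(0)=\int u\,\cB-\int\cR\,\widetilde\Xi+\frac{p-1}{p+1}\int u^{p+1}\big[(\tr M-\ell\sigma)^2+\ell\sigma^2-\tr M^2\big].
\end{equation}

In this step the domain is fixed and constants may depend on it. The functions $u$ and $\phi$ belong to $C^2(\overline\cO)$ and vanish on $\partial\cO$, where $\nabla u\ne0$. So $h$ is Lipschitz in $\overline\cO$. By \eqref{Hbounds} we have $H^{-1}(\nabla w,\nabla w)\le2w$ and
\[
0\le g\le\frac2\delta u^{-\kappa}|\nabla h|^2+4h^2 .
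\]
As $\kappa<1$, both $g$ and $\Xi/u$ belong to $L^1(\cO)$.

Differentiating the equations for $u$ and $\tphi$ and using \eqref{cov}, we find
\begin{equation}\label{Bid}
\cB=\cL\Xi-p(p-1)u^{p-2}\phi^2+2\partial_e(\bc'\cdot Z)-\partial_e^2\cR .
\end{equation}
Let $\zeta_t=\zeta(u/t)$, where $\zeta$ is smooth and nondecreasing, with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. The function $\cL(\zeta_tu)-\zeta_t\cL u$ is supported in $\{t\le u\le2t\}$ and is bounded by $C/u$. Also $\cL u=\cR-(p-1)u^p$.

Multiply \eqref{Bid} by $\zeta_tu$, integrate by parts and let $t\to0$. By \eqref{Bpos}, monotone convergence applies to the left-hand side. We obtain
\[
\int u\,\cB=-(p-1)\int\big(u^p\Xi+pu^{p-1}\phi^2\big)+\int\cR\,(\Xi-\partial_e^2u)-2\int(\bc'\cdot Z)\,\partial_eu .
\]
The right-hand side is finite, so $\mathcal I<\infty$ by \eqref{Bpos}. By \eqref{cov} and \eqref{J2}, the last two terms add up to $\int\cR\widetilde\Xi+2\partial_e^2\cJ(0)$.

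It remains to integrate the identity of Lemma \ref{lem:identities}(ii) against $\zeta_t$. The matrix $H^{1/2}MH^{-1/2}$ is symmetric and similar to $M$, so its operator norm is at most $|M|$. In the notation of that proof, this gives $k^2\le2g$ and $|j|\le|M|\sqrt{2g}$. Hence
\[
|Y\cdot\nabla\zeta_t|\le C\big(|M|^2+g+h^2\big)\mathbf 1_{\{t\le u\le2t\}} .
\]
The divergence term therefore disappears as $t\to0$, and \eqref{formula} follows.

\medskip
\emph{Step 2. For every $r\ge2$, with constants independent of the domain,}
\begin{equation}\label{local}
\|\tphi\|_{C^4(B_r)}+|\bc'|\le C_r\,\mathcal I^{1/2},\qquad\int_\cO\big(u^{2+\kappa}|M|^2+u^2\sigma^2\big)\le C\,\mathcal I .
\end{equation}

Let $\bar X$ be the mean of $\widetilde X$ over $B_1$. By \eqref{phiX} and Poincar\'e's inequality,
\[
\|\tphi+\bar X\cdot\nabla u\|_{L^2(B_{r+1})}\le C_r\,\mathcal I^{1/2}.
\]
Since $\int\tphi Z=0$ and $\int Z\otimes\nabla u$ converges to an invertible matrix, $|\bar X|\le C\mathcal I^{1/2}$. This bounds $\tphi$ in $L^2(B_{r+1})$. Testing $\cL\tphi=\bc'\cdot Z$ with $Z$ bounds $\bc'$, and elliptic estimates give the first inequality.

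Consequently $|\cB|+|\widetilde\Xi|\le C\mathcal I$ in $B_{r_0}$. The last integral in \eqref{formula} is also bounded by $C\mathcal I$. The second inequality now follows from \eqref{Bpos}, \eqref{formula} and $\partial_e^2\cJ(0)\le0$.

\medskip
\emph{Step 3. Conclusion.}

We have $\mathcal I>0$. Otherwise $\sigma=0$ and $\widetilde X$ is constant, so $\tphi=0$ by the constraint in \eqref{eqphi}. Then $\partial_eu$ would vanish on $\partial\cO$, against Hopf's lemma.

By \eqref{local}, along a subsequence $\mathcal I^{-1/2}\tphi\to\Phi$ in $C^3_{loc}(\R^N)$, and
\[
(-\Delta+1-pU^{p-1})\Phi=\bar\bc\cdot Z,\qquad\int\Phi Z=0
\]
for some $\bar\bc\in\R^N$. Let $M_\infty$ and $\sigma_\infty$ be defined by \eqref{objects} from $U$ and $\Phi$. Since $\kappa<p-1$, \eqref{bounds} and \eqref{local} show that the contribution of $\{|x|>r\}$ to $\mathcal I$ is a uniformly small fraction of $\mathcal I$ when $r$ is large. Hence
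\begin{equation}\label{limit}
\int U^{p+1}\big(|M_\infty|^2+\sigma_\infty^2\big)=1,\qquad U\sigma_\infty\in L^2(\R^N).
\end{equation}
With $W=U^{-\beta}$, the definition of $\sigma_\infty$ reads
\[
\gamma U\sigma_\infty=\frac{W'}{W''}\Big(\partial_r\Phi-(\beta+1)\frac{U'}U\Phi\Big)-\Phi=:A_1(r)\,\partial_r\Phi+A_2(r)\,\Phi .
\]
By Lemma \ref{lem:U}, both $A_1$ and $A_2$ tend to $1/\beta$ at infinity.

Let $y(r)$ be the coefficient of a spherical harmonic in the expansion of $\Phi$. For $r\ge r_0$ it satisfies
\[
(r^{N-1}y')'=r^{N-1}(1-pU^{p-1})\,y,\qquad1-pU^{p-1}\ge\tfrac12 .
\]
So $r^{N-1}yy'$ is nondecreasing there. If it became positive, $|A_1y'+A_2y|$ would stay away from zero at infinity, contrary to \eqref{limit}. Hence $y$ is bounded, and therefore decays exponentially.

Thus the projection of $\Phi$ on the spherical harmonics of any given degree lies in $H^1(\R^N)$. The components of $Z$ have degree one, so \eqref{bordered} applies to each projection. We conclude that $\Phi=0$, which contradicts \eqref{limit}.
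\end{proof}

\section{Proof of Theorem \ref{thm:spike}}\label{sec:spike}

Let $v_n$ be as in the theorem. We put
\[
R=R_n:=1/\eps_n,\qquad\Omega_n:=R\,\Omega,\qquad u_n(x):=v_n(x/R),\qquad\cC_n:=\{u_n\ge\theta\}.
\]
Then $u_n$ solves \eqref{eq} in $\Omega_n$, and $\cC_n\neq\emptyset$ because $\max u_n\ge1$. Since $\Omega$ is smooth and convex, there is $d_0>0$ such that $\Omega$ is a union of open balls of radius $d_0$, and every boundary point is touched by one of them.

\subsection{Uniform bounds}

\begin{lemma}\label{lem:apriori}
The functions $u_n$ are uniformly bounded, and $\dist(\cC_n,\partial\Omega_n)\ge d_0R/2$ for large $n$.
\end{lemma}
\begin{proof}
A cap of $\Omega_n$ of depth at most $d_0R$ is reflected into $\Omega_n$ by its bounding hyperplane. By the moving plane method \cite{GNN,BN}, for every unit vector $e$ we have $\partial_eu_n<0$ in the open cap of depth $d_0R$ in the direction $e$. So the maximum points of $u_n$ are at distance at least $d_0R$ from the boundary. The usual blow-up argument and the Liouville theorem for $-\Delta u=u^p$ in $\R^N$ \cite{GS} give the uniform bound.

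Suppose that $x\in\cC_n$ is at distance less than $d_0R/2$ from $\partial\Omega_n$. Let $e$ be the outer normal at the nearest boundary point. Then $x'=x-\frac14d_0R\,e$ belongs to $\cC_n$, and $B_{d_0R/4}(x')$ lies in the cap in the direction $e$. By Lemma \ref{lem:monotone} and the interior gradient estimate, this is impossible for large $n$.
\end{proof}

Passing to a subsequence, $R^{-1}\cC_n$ converges in the Hausdorff distance to a compact set $\cS\subset\Omega$ with $\dist(\cS,\partial\Omega)\ge d_0/2$. By Lemma \ref{lem:decay},
\begin{equation}\label{decayn}
u_n(x)\le C_\eta e^{-(1-\eta)\dist(x,\cC_n)} .
\end{equation}
The same lemma shows that $\cC_n$ lies within a bounded distance of $\{u_n\ge2\theta\}$.

\subsection{The outermost spikes are isolated}

\begin{proposition}\label{prop:exposed}
Suppose that $\xi$ is the only maximum point in $\cS$ of $x\mapsto x\cdot e_0$, for some unit vector $e_0$. Then there is $r>0$ such that $\cC_n\cap B_{rR}(R\xi)$ has bounded diameter. In particular $\xi$ is isolated in $\cS$. Moreover, along a subsequence, there are points $x_n$ with $x_n/R\to\xi$ and $u_n(x_n+\cdot)\to U$ in $C^2_{loc}$.
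\end{proposition}

\begin{proof}
We may assume $\xi=0$. Let $r\in(0,d_0/16]$ be a small number, chosen in Step 3. There is $\eta\in(0,r]$ such that, for all unit vectors $e$ near $e_0$ and all large $n$,
\begin{equation}\label{cap}
\cC_n\cap\{x\cdot e\ge-\eta R\}\subset B_{rR}.
\end{equation}
Fix such an $e$ and let $h_n=\max_{\cC_n}x\cdot e$, so that $-o(R)\le h_n\le rR$. For $t\ge-\eta R$ let $x^t$ be the reflection of $x$ in $\{x\cdot e=t\}$, and put
\[
z_t(x):=u_n(x)-u_n(x^t)\qquad\mbox{for }x\cdot e\ge t .
\]

\medskip
\emph{Step 1. A maximum principle with an error.}

Suppose that $x\cdot e\ge t$ and $x^t\notin\Omega_n$, and let $y\in\cC_n$. If $y\cdot e\le t$, then $|x-y|\ge|x^t-y|\ge d_0R/2$. Otherwise $|y-y^t|\le4rR$ by \eqref{cap}, and $|x-y|=|x^t-y^t|\ge d_0R/4$. By \eqref{decayn} it follows that
\[
z_t\le\alpha_n:=Ce^{-d_0R/8}\qquad\mbox{outside }D_t:=\{x\cdot e>t:\ x,\,x^t\in\Omega_n\}.
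\]
In $D_t$ we have $\Delta z_t=c_tz_t$ with $|c_t|\le C_0$, and $c_t\ge\frac12$ at the points outside $\cC_n$ where $z_t>0$. Fix $s_0>0$ with $C_0s_0^2<1$. We claim that
\begin{equation}\label{MP}
z_t\le0\ \mbox{ on }\cC_n\cap\{x\cdot e\ge t+s_0\}\qquad\Longrightarrow\qquad z_t\le2\alpha_n .
\end{equation}
Let $\omega=2-\big(1-(x\cdot e-t)/s_0\big)_+^2$, which takes values in $[1,2]$. Suppose that $z_t/\omega$ has a maximum $k>\alpha_n$, at a point $x$, necessarily in $D_t$. If $x\cdot e<t+s_0$, then $-2C_0k\le\Delta z_t(x)\le-2k/s_0^2$, which is impossible. If $x\cdot e\ge t+s_0$, then $x$ is a maximum point of $z_t$ and $x\notin\cC_n$. So $\Delta z_t(x)>0$, which is again impossible. This proves \eqref{MP}.

\medskip
\emph{Step 2. The plane stops at bounded depth.}

Let $t_n$ be the least $t\ge-\eta R$ such that $z_s\le2\alpha_n$ for all $s\ge t$. By \eqref{MP}, $t_n\le h_n-s_0$.

Suppose that $h_n-t_n\to\infty$ along a subsequence. Center $u_n$ at a point of $\cC_n$ where $x\cdot e=h_n$. In the limit we obtain a positive solution of \eqref{eq} in $\R^N$ which is nonincreasing in the direction $e$ and tends to zero as $x\cdot e\to\infty$. Its derivative in the direction $e$ is negative by the strong maximum principle. This contradicts Lemma \ref{lem:monotone}.

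So $h_n-t_n$ is bounded, and $t_n>-\eta R$ for large $n$. Hence there is $x^*\in\cC_n$ with
\[
x^*\cdot e\ge t_n+s_0/2,\qquad z_{t_n}(x^*)\ge0 .
\]
Indeed, otherwise the hypothesis in \eqref{MP} would hold for all $t$ slightly smaller than $t_n$.

\medskip
\emph{Step 3. Approximate symmetry.}

The set $B_{4rR}\cap\{x\cdot e>t_n\}$ is contained in $D_{t_n}$. In this set the function $\hat z=4\alpha_n-z_{t_n}$ is positive and satisfies $|\Delta\hat z|\le C_0\hat z$. Also $\hat z(x^*)\le4\alpha_n$. A Harnack chain gives
\[
\hat z\le4\alpha_n\,e^{C_1(rR+1)}\qquad\mbox{in }B_{3rR}\cap\{x\cdot e\ge t_n+s_0/2\},
\]
with $C_1$ independent of $r$. We choose $r$ with $C_1r<d_0/8$. Then $z_{t_n}\to0$ uniformly in the last set.

Let $y\in B_{rR}$ satisfy $u_n(y)\ge2\theta$. If $y\cdot e<2t_n-h_n$, then $y^{t_n}$ lies in that set and outside $\cC_n$, so $z_{t_n}(y^{t_n})\le-\theta$. This is excluded for large $n$. Hence $\{u_n\ge2\theta\}\cap B_{rR}$ lies in the slab $\{2t_n-h_n\le y\cdot e\le h_n\}$, which has bounded width.

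Using $N$ linearly independent vectors $e$, we see that $\{u_n\ge2\theta\}\cap B_{rR}$ has bounded diameter. Then so has $\cC_n\cap B_{rR/2}$. Centered at a point of this set, $u_n$ converges along a subsequence to a positive solution of \eqref{eq}, which decays by \eqref{decayn}. By Lemma \ref{lem:U} the limit is a translate of $U$.
\end{proof}

\subsection{There is only one spike}
From now on $\cJ$ is the reduced energy of $\cO=\Omega_n$. We shall use the following consequence of the invertibility of $\int Z\otimes\nabla U$:
\begin{equation}\label{center}
\begin{gathered}
\mbox{if $f_n(x_n+\cdot)\to U$ in $H^1(\R^N)$, then $\textstyle\int f_nZ_{y_n}=0$}\\
\mbox{for some $y_n$ with $|y_n-x_n|\to0$.}
\end{gathered}
\end{equation}
Let $K$ be the fundamental solution of $-\Delta+1$. It is positive and radial, and $K'/K\to-1$ at infinity.

For a continuous function $\varphi$, we write $f_n\preceq e^{-R\varphi}$ on a set $A$ if, for every $\eta>0$ and all large $n$,
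\[
|f_n(Rx)|\le e^{R(\eta-\varphi(x))}\qquad\mbox{for all }x\in A .
\]
For instance \eqref{decayn} gives $u_n\preceq e^{-R\dist(x,\cS)}$ on $\Omega$. Since $Ke^{(1-\eta)|x|}$ is integrable for every $\eta>0$,
\begin{equation}\label{conv}
f_n\preceq e^{-R\varphi}\mbox{ on }A\quad\Longrightarrow\quad K*(f_n\mathbf 1_{RA})\preceq e^{-R\inf_{y\in A}(|x-y|+\varphi(y))}\mbox{ on }\Omega .
\end{equation}

\begin{proposition}\label{prop:one}
The set $\cS$ is a single point.
\end{proposition}

\begin{proof}
Suppose not. Let $\xi_+,\xi_-\in\cS$ realize the diameter of $\cS$, and let $e=(\xi_+-\xi_-)/|\xi_+-\xi_-|$. Proposition \ref{prop:exposed} applies to $\xi_\pm$ with $e_0=\pm e$. We shall find points $y_n^\pm$ with $y_n^\pm/R\to\xi_\pm$ such that, for any unit vectors $e_n\to e$ and along a subsequence,
\begin{equation}\label{forces}
\partial_{e_n}\cJ(y_n^+)<0<\partial_{e_n}\cJ(y_n^-).
\end{equation}
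Take $e_n$ parallel to $y_n^+-y_n^-$. Since $\Omega$ is convex, Theorem \ref{thm:convex} applies on the whole segment joining these points, and it contradicts \eqref{forces}.

By symmetry it suffices to treat $\xi=\xi_+$. The set $\cS'=\cS\setminus\{\xi\}$ is compact. Let $D=\dist(\xi,\cS')$, and fix $s\in(0,d_0/4)$ such that $(\xi-x)\cdot e\ge3s$ on $\cS'$. In particular $s\le D/3$. Split $\Omega$ into
\[
A_1=\Omega\cap B_{D/2}(\xi),\qquad A_2=\{\dist(\cdot,\cS')<s\},\qquad A_3=\Omega\setminus(A_1\cup A_2).
\]
Let $V_i\in H^1_0(\Omega_n)$ solve $-\Delta V_i+V_i=u_n^p\mathbf 1_{RA_i}$. Then $u_n=V_1+V_2+V_3$ and $0\le V_i\le K*(u_n^p\mathbf 1_{RA_i})$. We put
\[
\Theta:=K*(u_n^p\mathbf 1_{RA_2}).
\]

\medskip
\emph{Step 1. There is $\tau>0$ such that, on $\Omega$,}
\begin{equation}\label{LD}
V_1\preceq e^{-R|x-\xi|},\qquad\Theta\preceq e^{-R(D-|x-\xi|)},\qquad V_2+V_3-\Theta\preceq e^{-R(D+\tau-|x-\xi|)} .
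\end{equation}

The first bound follows from \eqref{conv}. So does $\Theta\preceq e^{-R\dist(x,\cS')}$, which implies the second. For $y\in A_3$ we have
\[
|y-\xi|+p\dist(y,\cS)\ge D+(p-1)s,
\]
whether the point of $\cS$ nearest to $y$ is $\xi$ or lies in $\cS'$. By \eqref{conv} this bounds $V_3$ as required.

The function $\Theta-V_2\ge0$ solves the homogeneous equation and equals $\Theta$ on $\partial\Omega_n$. Let $E=\{x\in\Omega_n:\dist(x,\partial\Omega_n)<1\}$. There $|\nabla\Theta|\le2\Theta$, so the maximum principle gives $\Theta-V_2\le C\,K*(\Theta\mathbf 1_E)$. Since $\Omega$ is convex, no point of $\partial\Omega$ lies on a segment joining $\xi$ to $\cS'$. Hence
\[
\min_{z\in\partial\Omega}\big(|z-\xi|+\dist(z,\cS')\big)>D .
\]
Applying \eqref{conv} in a thin neighborhood of $\partial\Omega$ completes the proof of \eqref{LD}.

\medskip
\emph{Step 2. A formula for the gradient of $\cJ$.}

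Let $x_n$ be given by Proposition \ref{prop:exposed}. By \eqref{decayn}, $u_n\le Ce^{-|x-x_n|/4}$ in $RA_1$. Hence $V_1(x_n+\cdot)\to U$ in $H^1$. Let $y_n=y_n^+$ be given by \eqref{center} for $V_1$. We use the notation of Section \ref{sec:prelim} for the point $y_n$ and the direction $e_n$. In particular $u=u_{y_n}$.

The residual of $V_1$ is
\[
\cE:=-\Delta V_1+V_1-V_1^p=u_n^p\mathbf 1_{RA_1}-V_1^p .
\]
Outside $RA_1$ it equals $-V_1^p$. In $RA_1$ it equals $q_n(V_2+V_3)$, where
\[
0\le q_n\le pu_n^{p-1},\qquad q_n(y_n+\cdot)\to pU^{p-1}\ \mbox{ locally uniformly}.
\]
By \eqref{LD}, $\cE\preceq e^{-R\min\{D,\,pD/2\}}$. After decreasing $\tau$, \eqref{stab} therefore gives
\[
\|V_1-u\|_{H^1}^2+|\bc|^2\le C\|\cE\|_{L^2}^2\le e^{-R(D+\tau)} .
\]
For $t_1,t_2\ge0$ in a bounded set,
\[
t_1\,\big|t_2^p-t_1^p-pt_1^{p-1}(t_2-t_1)\big|\le C(t_2-t_1)^2,
\]
as one sees by distinguishing the cases $|t_2-t_1|\le t_1/2$ and $|t_2-t_1|>t_1/2$. Since $|\phi|\le Cu$, it follows that
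\[
\int\cE\phi=\int\cR\phi+\int(V_1-u)\,\cL\phi+O\big(\|V_1-u\|_{L^2}^2\big).
\]
Now use \eqref{eqphi}, \eqref{J1} and $\int(V_1-u)Z_{y_n}=0$. We obtain
\[
\partial_{e_n}\cJ(y_n)=\int\cE\phi+O\big(e^{-R(D+\tau)}\big).
\]
By \eqref{bounds} and \eqref{LD}, we have $\cE\phi\preceq e^{-R(p+1)D/2}$ outside $A_1$, and $q_n\phi\preceq e^{-Rp|x-\xi|}$ on $A_1$. Since $p>1$, another use of \eqref{LD} gives, with a smaller $\tau>0$,
\begin{equation}\label{gradJ}
\partial_{e_n}\cJ(y_n)=\int_{B_{sR}(R\xi)}q_n\,\Theta\,\phi+O\big(e^{-R(D+\tau)}\big).
\end{equation}

\medskip
\emph{Step 3. The sign.}

The set $RA_2$ contains a ball of fixed radius, at distance $R(D+o(1))$ from $y_n$, on which $u_n\ge\theta/2$. Hence $\Theta(y_n)\ge e^{-R(D+o(1))}$, and the error in \eqref{gradJ} is $o(\Theta(y_n))$.

If $x\in B_{sR}(R\xi)$ and $y\in RA_2$, then $(x-y)\cdot e\ge sR$ and $|x-y|\le CR$. Since $K'/K\to-1$, there is $c_0>0$ such that
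\[
|\nabla\Theta|\le(1+o(1))\,\Theta,\qquad\partial_e\Theta\le-c_0\Theta\qquad\mbox{in }B_{sR}(R\xi).
\]
So along a subsequence $\Theta(y_n+\cdot)/\Theta(y_n)$ converges in $C^1_{loc}$ to a positive function $\Theta_\infty$, with $|\nabla\Theta_\infty|\le\Theta_\infty$ and $\partial_e\Theta_\infty<0$.

In the same ball $|q_n\phi|\le C_\eta e^{-p(1-\eta)|x-y_n|}$. Choosing $\eta$ with $p(1-\eta)>1$, dominated convergence gives
\[
\frac{\partial_{e_n}\cJ(y_n)}{\Theta(y_n)}\longrightarrow-\int_{\R^N}pU^{p-1}\,\partial_eU\;\Theta_\infty=\int_{\R^N}U^p\,\partial_e\Theta_\infty<0 .
\]
This proves \eqref{forces}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spike}]
By Proposition \ref{prop:one}, $\cS=\{\xi\}$. Proposition \ref{prop:exposed} then shows that $\cC_n$ has bounded diameter and that $u_n(x_n+\cdot)\to U$ in $C^2_{loc}$. By \eqref{decayn} and the equation, the convergence holds in $H^1(\R^N)$. We take $\xi_n=\eps_nx_n$.
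\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{proof}
Problem \eqref{problem} always has a least energy solution, and this solution has Morse index one. It is therefore enough to show that uniqueness, nondegeneracy and the convexity property cannot fail along a sequence $\eps_n\to0$.

Let $v_n$ be any solutions, and let $u_n$ be their rescalings. By Theorem \ref{thm:spike} and \eqref{center}, along a subsequence there are points $y_n$ with
\[
\dist(y_n,\partial\Omega_n)\to\infty,\qquad F_{y_n}(u_n,0)=0,\qquad\|u_n-U(\cdot-y_n)\|_{H^1}\to0 .
\]
By Lemma \ref{lem:LS}, $u_n=u_{y_n}$ and $\bc_{y_n}=0$ for large $n$. So $\nabla\cJ(y_n)=0$ by \eqref{J1}.

The set $\{y\in\Omega_n:\dist(y,\partial\Omega_n)>R_1\}$ is convex. By Theorem \ref{thm:convex} it contains at most one critical point of $\cJ$. Hence any two sequences of solutions coincide along a subsequence, which proves uniqueness. By Proposition \ref{prop:power}, $u_n^{-\beta}$ has positive definite Hessian.

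Finally, let $\varphi\in H^1_0(\Omega_n)$ satisfy $\cL\varphi=0$, and translate so that $y_n=0$. The matrix $\int Z\otimes\nabla u_n$ is invertible, so there is $e\in\R^N$ with
\[
\int\varphi Z=-\int\partial_eu_n\,Z .
\]
Let $\phi$ and $\bc'$ correspond to this vector $e$. Since $\cR=0$, \eqref{eqphi} shows that $(\phi-\varphi,\bc')$ lies in the kernel of $DF_0(u_n,0)$. Thus $\varphi=\phi$ and $\bc'=0$. Then \eqref{J2} gives $\partial_e^2\cJ(0)=0$, and Theorem \ref{thm:convex} forces $e=0$. Hence $\varphi=0$, and the solution is nondegenerate.
\end{proof}

\end{document}
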